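\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\reals{{\mathbb R}}
\def\eps{\varepsilon}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\C{{\mathcal C}}
\def\F{{\mathcal F}}
\def\K{{\mathcal K}}
\def\G{{\mathcal G}}
\DeclareMathOperator{\conv}{conv}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Fourteen Concurrent Lines Cross Any Finite Family of\\ Pairwise Intersecting Convex Sets in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2026 Rubin proved that for any $n$ pairwise intersecting convex sets in $\reals^3$, some line crosses $cn$ of them. His constant $c>0$ comes from several nested applications of Ramsey's theorem. He conjectured that $O(1)$ lines suffice to cross all of the sets.

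We show that one can take $c=1/13$, and that the whole family is crossed by $14$ lines through a common point. We also show that no bounded number of lines parallel to a common plane suffices. In particular, three lines may be necessary.

The upper bounds follow from an analysis of the intersection graph of the cones dual to the sets, as seen from a moving point, combined with a fixed-point argument.
\end{abstract}

\section{Introduction}

We write $[n]=\{1,\ldots,n\}$. A collection of lines \emph{crosses} a family $\K$ of convex sets if each member of $\K$ meets at least one of the lines. Convex sets are non-empty, and families may have repeated members.

\subsection{Helly-type theorems}

By Helly's theorem, a finite family of convex sets in $\reals^d$ has a common point as soon as every $d+1$ or fewer of its members do. Weaker local hypotheses still yield a piercing set of bounded size, by the $(p,q)$-theorem of Alon and Kleitman \cite{AKl}. Alon and Kalai \cite{AKa} proved the corresponding statement for hyperplanes.

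Lines in $\reals^3$ behave differently. They satisfy no such theorem, as was shown by Alon, Kalai, Matou\v{s}ek and Meshulam \cite{AKMM}. Moreover, Cheong, Goaoc and Holmsen \cite{CGH} showed that they have no weak $\eps$-nets of bounded size. Such nets are the usual tool for passing from a fraction of a family to all of it.

\subsection{Lines and pairwise intersecting convex sets in $\reals^3$}

Mart\'inez-Sandoval, Rold\'an-Pensado and Rubin \cite{MRR} raised the question whether pairwise intersections force a line through a fixed fraction of the sets; see also B\'ar\'any and Kalai \cite[Problem 8.1]{BK}. An example of Darrow (see \cite{Bar}) shows that the fraction cannot exceed $4/5$. B\'ar\'any \cite{Bar} obtained the fraction $1/14$ for cylinders, remarked that it can be raised to about $1/11.9$, and asked whether $100$ lines cross all of the cylinders. He also crossed families of well-rounded sets by boundedly many concurrent lines. B\'ar\'any, Dillon, P\'alv\"olgyi and Varga \cite{BDPV} treated two cross-intersecting families, each lying in parallel planes. The general question was answered by Rubin.

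\begin{theorem}[Rubin \cite{Rubin}]\label{Thm:Rubin}
There is a constant $c>0$ such that, for any $n$ pairwise intersecting convex sets in $\reals^3$, some line crosses at least $cn$ of them.
\end{theorem}

No value of $c$ is computed in \cite{Rubin}; it depends on a composition of hypergraph Ramsey numbers. Among the problems left open there is the following.

\begin{conjecture}[Rubin \cite{Rubin}]\label{Conj:Rubin}
Every finite family of pairwise intersecting convex sets in $\reals^3$ can be crossed by $O(1)$ lines.
\end{conjecture}

\subsection{Our results}

We prove both statements with small explicit constants, and with concurrent lines.

\begin{theorem}\label{Thm:Main}
Let $\K$ be a family of $n\geq 1$ pairwise intersecting convex sets in $\reals^3$.
\begin{enumerate}
\item[(a)] $\K$ can be crossed by $14$ lines through a common point. The direction of one of these lines can be prescribed.
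\item[(b)] Some line crosses at least $n/13$ members of $\K$.
\end{enumerate}
\end{theorem}

The next result shows that ``concurrent'' cannot be replaced by ``parallel'' or by ``coplanar'', even if the number of lines is increased.

\begin{theorem}\label{Thm:Lower}
For every $m\geq 1$ there is a finite family of pairwise intersecting compact convex sets in $\reals^3$ which cannot be crossed by $m$ lines parallel to a common plane.
\end{theorem}

Any two lines are parallel to a common plane. Hence the optimal number of lines in Conjecture \ref{Conj:Rubin} lies between $3$ and $14$. We have not determined it.

Here is an outline of the proof of Theorem \ref{Thm:Main}(a), which does not use Theorem \ref{Thm:Rubin}. Fix a point $p$, and discard the sets that meet the vertical line through $p$. Represent each remaining set by the cone of vectors that separate it from $p$, and consider the intersection graph of these cones. Three suitably placed cones leave little room for the other components of the graph: apart from one angular range, the sets in those components are crossed by at most five lines through $p$. We deduce that if $14$ lines through $p$ do not suffice, then exactly one component needs more than six lines. If this happened at every $p$, we could assign to each point a connected open subset of the sphere, disjoint from its antipodal copy and stable under small motions of the point. A Brouwer-type argument excludes such an assignment.

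Fixed-point methods were applied to line transversals in the plane by McGinnis and Zerbib \cite{MZ}. Our topological step follows the method of Eilenberg and Montgomery \cite{EM} for maps with acyclic values.

\subsection{Paper organization}

Section \ref{Sec:Prelim} introduces the cones and states three auxiliary theorems, from which Theorem \ref{Thm:Main} is derived in Section \ref{Sec:Main}. The two geometric ones are proved in Section \ref{Sec:Planes}, and the topological one in Section \ref{Sec:Top}. Section \ref{Sec:Lower} contains the proof of Theorem \ref{Thm:Lower}, and Section \ref{Sec:Discuss} lists consequences and open problems.

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Systems of cones}

\noindent{\bf Definition.} A \emph{cone} is a non-empty open convex set $A\subset\reals^3\setminus\{0\}$ that is closed under multiplication by positive scalars. A \emph{system} is a finite family $\A$ of cones such that
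\begin{equation}\label{Eq:System}
A\cap(-B)=\emptyset\qquad\text{for all }A,B\in\A.
\end{equation}
In Sections \ref{Sec:Prelim}--\ref{Sec:Planes}, planes pass through the origin unless they are called affine. A plane \emph{avoids} a cone if the two are disjoint. For a finite family $\G$ of cones, $\tau(\G)$ is the least number of planes such that each member of $\G$ is avoided by one of them. Thus $\tau$ is monotone and subadditive, and $\tau(\emptyset)=0$.

For a compact convex set $K$ and a point $p\notin K$, the set
\[
K^p:=\{f\in\reals^3\mid \ip{f}{x-p}>0\text{ for all }x\in K\}
\]
is a cone. We will use three of its properties.
\begin{enumerate}
\item[(P1)] If $K\cap L\neq\emptyset$, then $K^p\cap(-L^p)=\emptyset$.
\item[(P2)] The line $p+\reals v$ meets $K$ if and only if the plane $v^\perp$ avoids $K^p$.
\item[(P3)] The condition $f\in K^p$ is open in the pair $(p,f)$.
\end{enumerate}
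Here (P1) follows by evaluating $f$ at a common point, (P2) by strict separation after projecting along $v$, and (P3) by compactness.

\subsection{Avoiding the other components by few planes}

\noindent{\bf Definition.} The \emph{components} of a system are the connected components of its intersection graph, viewed as subfamilies. A \emph{block} is a union of components, possibly empty. By \eqref{Eq:System}, if $A$ belongs to a block and $B$ does not, then
\begin{equation}\label{Eq:Apart}
(A\cup -A)\cap(B\cup -B)=\emptyset.
\end{equation}
Three pairwise intersecting members $A_1,A_2,A_3$ of a system form a \emph{hollow triple} if there are $f_i\in A_i$ with $f_1+f_2+f_3=0$. This is a dual relative of the strictly $2$-intersecting triples used in \cite{Rubin}.

\begin{theorem}\label{Thm:Four}
If a component $\C$ of a system $\A$ contains a hollow triple, then $\tau(\A\setminus\C)\leq 4$.
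\end{theorem}

Systems without hollow triples have a Helly property.

\begin{lemma}\label{Lem:Clique}
In a system without hollow triples, every pairwise intersecting subfamily $\G$ satisfies $\tau(\G)\leq 1$.
\end{lemma}

\begin{proof}
If the open convex set $\conv(\bigcup\G)$ misses the origin, then some plane is disjoint from it. Otherwise we apply the Fenchel--Bunt theorem \cite{Egg}: each point in the convex hull of a connected set $X\subset\reals^d$ is a convex combination of at most $d$ points of $X$. It expresses $0$ as a sum of one, two or three vectors of $\bigcup\G$. One is impossible as cones miss the origin, two contradict \eqref{Eq:System}, and three give a hollow triple.
\end{proof}

Now suppose that all cones of a system $\A$ meet a plane $E$. Let $P(E)\cong\reals/\pi\mathbb Z$ be the circle of lines in $E$ through the origin. The lines that meet a cone $A$ form a non-empty open arc $D(A)\subset P(E)$. By \eqref{Eq:Apart}, cones in different components have disjoint arcs. We fix pairwise distinct \emph{directions} $d(A)\in D(A)$, for $A\in\A$.

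\begin{theorem}\label{Thm:Five}
Let $\A$ be a system without hollow triples, all of whose cones meet a plane $E$. Let $\G$ be a block, and let $I\neq P(E)$ be a closed arc whose endpoints are directions of members of $\G$. If $\tau(\{A\in\G\mid d(A)\in I\})>1$, then
\[
\tau(\{B\in\A\setminus\G\mid d(B)\notin I\})\leq 5.
\]
\end{theorem}

\subsection{A topological obstruction}

Let $S^2$ be the unit sphere. For $U\subset\reals^3\times S^2$ and $p\in\reals^3$, put $U_p:=\{f\mid (p,f)\in U\}$.

\begin{theorem}\label{Thm:Top}
Let $R>0$. No open set $U\subset\reals^3\times S^2$ has both of the following properties.
\begin{enumerate}
\item[(i)] Every $U_p$ is non-empty, connected, and disjoint from $-U_p$.
\item[(ii)] If $|p|=R$, then $-p/R\in U_p$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{Thm:Main}}\label{Sec:Main}

We first single out a component in every system that is hard to avoid.

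\begin{lemma}\label{Lem:Dominant}
Let $\A$ be a system all of whose cones meet a plane $E$.
\begin{enumerate}
\item[(a)] If $\tau(\A)>13$, then exactly one component $\C$ satisfies $\tau(\C)>6$.
\item[(b)] Let $N\geq 1$ be an integer such that no plane avoids more than $N$ members of $\A$. If $|\A|>12N$, then exactly one component $\C$ satisfies $|\C|>6N$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the setting of (b), every subfamily $\G$ satisfies $|\G|\leq N\tau(\G)$. So if $\A$ contains a hollow triple, then by Theorem \ref{Thm:Four} its component is the unique one required, in either part. We may therefore assume that there is no hollow triple, and use Theorem \ref{Thm:Five}.

\medskip
\noindent{\bf Part (a).} View the directions as numbers in $[0,\pi)$. For a block $\G$, let $t(\G)$ be the least $t$ with $\tau(\{A\in\G\mid d(A)\leq t\})>1$, and put $t(\G)=\pi$ if there is no such $t$. Then
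\[
\tau(\{A\in\G\mid d(A)<t(\G)\})\leq 1
\quad\text{and}\quad
\tau(\{B\in\A\setminus\G\mid d(B)\geq t(\G)\})\leq 5.
\]
The first bound holds by minimality. The second is trivial if $t(\G)=\pi$. Otherwise it follows from Theorem \ref{Thm:Five} with $I=[\min_{A\in\G}d(A),\,t(\G)]$.

Suppose that $\A$ is partitioned into blocks $\G_1,\ldots,\G_k$, and that $t(\G_i)$ is the smallest of their values. Among the cones outside $\G_i$, those with direction at least $t(\G_i)$ need at most five planes. The others need at most one plane for each of the other $k-1$ blocks. Thus, for every such partition,
\begin{equation}\label{Eq:Partition}
\tau(\A\setminus\G_i)\leq k+4\qquad\text{for some }i\in[k].
\end{equation}

By the case $k=2$, a block and its complement cannot both have $\tau>6$. This proves uniqueness. For existence, let $\G$ be an inclusion-minimal block with $\tau(\G)>6$, and suppose that it is not a single component. Then it splits into two blocks $\G_1,\G_2$, each with $\tau\leq 6$. The block $\G_3=\A\setminus\G$ has $\tau\leq 6$ as well. Now \eqref{Eq:Partition} with $k=3$ gives $\tau(\A)\leq 6+7=13$, a contradiction.

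\medskip
\noindent{\bf Part (b).} Let $\G$ be a block of size $s>N$. Its directions cut the circle $P(E)$ into $s$ gaps. Consider the $s$ closed arcs that consist of $N$ consecutive gaps. Each contains the directions of $N+1$ members of $\G$, so Theorem \ref{Thm:Five} applies to it. Hence at most $5N$ members of $\A\setminus\G$ have their directions outside this arc. On the other hand, the direction of each member of $\A\setminus\G$ lies outside exactly $s-N$ of the arcs. Therefore
\begin{equation}\label{Eq:Count}
(|\A|-s)(s-N)\leq 5Ns.
\end{equation}
Since $|\A|>12N$ and
\[
(12N-s)(s-N)=5Ns+(s-2N)(6N-s),
\]
no block has its size in $[2N,6N]$. If all components had size less than $2N$, adding them one at a time would produce such a block. So some component has size $s>6N$. By \eqref{Eq:Count}, its complement has size at most $5Ns/(s-N)<6N$, which proves uniqueness.
\end{proof}

We turn to the theorem. As usual, we may assume that the sets are compact: choose a point in each intersection $K\cap L$, for $K,L\in\K$, and replace each set by the convex hull of the chosen points that it contains. Choose $R$ so that all the sets lie in the open ball of radius $R$ about the origin.

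Let $v$ be the prescribed direction, which is arbitrary in part (b), and put $E=v^\perp$. For $p\in\reals^3$, let $\K_p$ consist of the members of $\K$ that miss the line $p+\reals v$, and let $\A_p=\{K^p\mid K\in\K_p\}$. By (P1) and (P2), $\A_p$ is a system all of whose cones meet $E$.

If part (a) fails, then $\tau(\A_p)>13$ for every $p$. If part (b) fails, let $N$ be the largest number of members of $\K$ crossed by one line. Then $n>13N$, so $|\A_p|>12N$ for every $p$, and no plane avoids more than $N$ members of $\A_p$. In either case, the corresponding part of Lemma \ref{Lem:Dominant} singles out a component of $\A_p$. Let $\C_p\subset\K_p$ be the family of sets whose cones form this component.

\begin{claim}\label{Claim:Stable}
For every $p$, and all $q$ sufficiently close to $p$, we have $\C_p\subset\C_q$.
\end{claim}

\begin{proof}
For $q$ near $p$, compactness gives $\K_p\subset\K_q$. By (P3), any two cones that intersect at $p$ still intersect at $q$. So the cones $K^q$, for $K\in\C_p$, lie in a single component of $\A_q$. In part (b) this component has more than $6N$ members, and the claim follows from uniqueness.

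In part (a), no six lines through $p$ cross $\C_p$. The same holds for all $q$ near $p$. Otherwise we could pass to a limit of six-tuples of lines through points $q_k\to p$, and the limit lines would cross the compact sets of $\C_p$. So the component in question has $\tau>6$, and uniqueness applies again.
\end{proof}

Define $U\subset\reals^3\times S^2$ by
\[
U_p:=S^2\cap\bigcup_{K\in\C_p}K^p.
\]
By Claim \ref{Claim:Stable} and (P3), $U$ is open. Each $U_p$ is non-empty and connected, since it comes from one component. It is disjoint from $-U_p$ by (P1). Finally, if $|p|=R$, then $\ip{-p}{x-p}=R^2-\ip{p}{x}>0$ for all $x\in\bigcup\K$, so $-p/R\in U_p$. This contradicts Theorem \ref{Thm:Top}. \hfill$\Box$

\section{Proofs of Theorems \ref{Thm:Four} and \ref{Thm:Five}}\label{Sec:Planes}

Both proofs take place in an affine chart. Let $E$ be a plane, let $z$ be a linear functional with kernel $E$, and let $\Pi$ be the affine plane $\{z=1\}$. A cone $B$ that meets $E$ has two \emph{branches}
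\[
B^+:=B\cap\Pi\qquad\text{and}\qquad B^-:=(-B)\cap\Pi.
\]
They are disjoint, non-empty, convex, and open in $\Pi$. They have the following properties.
\begin{enumerate}
\item[(B1)] If $\theta\in B\cap E$ and $t\geq 0$, then $B^++t\theta\subset B^+$ and $B^--t\theta\subset B^-$.
\item[(B2)] If $a\in B^+$ and $b\in B^-$, then $a-b\in B\cap E$.
\item[(B3)] If a line $\ell\subset\Pi$ misses both branches, then the plane spanned by $\ell$ avoids $B$.
\end{enumerate}
The first two hold because $B$ is closed under addition. For the third, if the plane meets the open set $B$, then it does so at some $f$ with $z(f)\neq 0$, and $f/z(f)\in\ell$ lies in a branch.

\bigskip
\noindent{\bf Proof of Theorem \ref{Thm:Four}.}
Let $A_1,A_2,A_3\in\C$ be a hollow triple, with $f_i\in A_i$ and $f_1+f_2+f_3=0$. The $f_i$ span a plane $E$, as otherwise two of them would point in opposite directions, contrary to \eqref{Eq:System}. Choose $z$ with kernel $E$. By openness, there are $o_{ij}\in A_i\cap A_j$ with $z(o_{ij})=\pm1$, for $i<j$. We may assume that $z(o_{12})=1$. Consider the wedges
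\[
W_{ij}:=\{o_{ij}+\alpha f_i+\beta f_j\mid \alpha,\beta>0\}.
\]
The relative boundary of $W_{ij}$ lies in $A_i\cup A_j$.

All three wedges lie in $\Pi$. Indeed, suppose that $z(o_{23})=-1$. The two rays from $-o_{23}$ in the directions $-f_2$ and $-f_3$ form a connected subset of $\Pi\cap(-A_2\cup-A_3)$. The first ray ends up outside $W_{12}$, and the second ends up inside it, because $-f_3=f_1+f_2$. So they meet the boundary of $W_{12}$, contrary to \eqref{Eq:System}. The argument for $o_{13}$ is the same.

Our first plane is $E$. If $B\in\A\setminus\C$ meets $E$, fix $\theta_B\in B\cap E$. By \eqref{Eq:Apart}, $\theta_B$ lies on none of the lines $\reals f_i$. Hence $\theta_B=\alpha f_i-\beta f_k$ with $\alpha,\beta>0$ and $i\neq k$. The unordered pair $\{i,k\}$ divides these cones into three classes, and it suffices to avoid each class by one plane. By symmetry, consider the class $\{1,3\}$. After replacing $B$ and $\theta_B$ by their negatives if necessary, we have
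\begin{equation}\label{Eq:Theta}
\theta_B=\alpha f_1-\beta f_3=(\alpha+\beta)f_1+\beta f_2=-\alpha f_2-(\alpha+\beta)f_3.
\end{equation}
By \eqref{Eq:Apart}, a branch of $B$ that meets a wedge is contained in it. So (B1) and \eqref{Eq:Theta} give
\[
B^+\subset W_{12},\qquad B^-\cap W_{12}=\emptyset,\qquad B^-\subset W_{23},\qquad B^+\cap W_{23}=\emptyset.
\]

Let $B,C$ belong to the class, and let $a\in B^+$ and $b\in C^-$. We cannot have $b=a+tf_2$, since $t\geq 0$ would give $b\in W_{12}$, and $t\leq 0$ would give $a\in W_{23}$. Project $\Pi$ along $f_2$ onto $\reals$, so that $f_1$ points in the positive direction. By (B1), the branches $B^+$ become open half-lines unbounded above, and the branches $C^-$ become open half-lines unbounded below. We have just seen that half-lines of different kinds are disjoint. So some point of $\reals$ lies in none of them. The line of $\Pi$ over this point misses all the branches, and (B3) provides the desired plane. \hfill$\Box$

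\bigskip
For Theorem \ref{Thm:Five} we need a variant of Carath\'eodory's theorem.

\begin{lemma}\label{Lem:Three}
Let $A_1,\ldots,A_s$ be cones, and let the vectors $e_i\in A_i\cap E$ lie in a common open half-plane of $E$ bounded by a line through the origin. If no plane avoids all of the $A_i$, then there are $f_1,f_2,f_3\in(A_1\cup\dots\cup A_s)\setminus E$ with $f_1+f_2+f_3=0$.
\end{lemma}

\begin{proof}
The open set $\conv(\bigcup_i A_i)$ contains the origin, so $0\in\conv\{g_1,\ldots,g_s\}$ for some $g_i\in A_i$. For $t\in[0,1]$, let $P_t$ be the convex hull of the points $(1-t)g_i+te_i\in A_i$. Then $0\in P_0$ and $0\notin P_1$. For the largest $t$ with $0\in P_t$, the origin is not an interior point of $P_t$ in $\reals^3$. It is therefore a convex combination of at most three of these points. Thus $0\in A_i+A_j+A_k$ for some indices, which need not be distinct. The pairs $(f_1,f_2)\in A_i\times A_j$ with $f_3:=-f_1-f_2\in A_k$ form a non-empty open subset of $\reals^6$, so we can choose all three vectors outside $E$.
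\end{proof}

\noindent{\bf Proof of Theorem \ref{Thm:Five}.}
Put $\B=\{B\in\A\setminus\G\mid d(B)\notin I\}$. The union of the lines in $I$ has the form $Q\cup-Q$, where $Q\subset E$ is a closed convex sector of angle less than $\pi$. For $B\in\B$, the arc $D(B)$ contains neither endpoint of $I$, and it contains a point outside $I$. Hence
\begin{equation}\label{Eq:Q}
B\cap(Q\cup-Q)=\emptyset.
\end{equation}

For each $A\in\G$ with $d(A)\in I$, choose one of the cones $A,-A$ that meets $Q$, and apply Lemma \ref{Lem:Three} to the chosen cones. We obtain three of them, say $A_1,A_2,A_3$ (not necessarily distinct), and vectors
\[
e_i\in A_i\cap Q,\qquad f_i\in A_i\setminus E,\qquad f_1+f_2+f_3=0.
\]
Note that \eqref{Eq:Apart} holds for each $A_i$ and each $B\in\B$. Choose the numbering, and the functional $z$ with kernel $E$, so that $z(f_1),z(f_3)>0>z(f_2)$. The points $u_i=f_i/z(f_i)\in\Pi$ then satisfy
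\begin{equation}\label{Eq:Between}
u_2=\lambda_1u_1+\lambda_3u_3,\qquad \lambda_1,\lambda_3>0,\qquad\lambda_1+\lambda_3=1.
\end{equation}
For $t\geq 0$ we have
\begin{equation}\label{Eq:Rays}
u_1+te_1\in A_1,\qquad u_2-te_2\in-A_2,\qquad u_3+te_3\in A_3,
\end{equation}
so no branch of a cone of $\B$ meets these three rays.

Our first three planes are spanned by the lines $\ell_i=u_i+\reals e_i$. We show that the cones of $\B$ that meet all three planes split into two pairwise intersecting families. Lemma \ref{Lem:Clique} then supplies the last two planes.

Let $B$ be such a cone, and fix a determinant on $E$. By \eqref{Eq:Q}, $\det(\theta,e)$ does not vanish on the connected set $(B\cap E)\times(Q\setminus\{0\})$. Replacing $B$ by $-B$ for the moment, if necessary, we have
\begin{equation}\label{Eq:Det}
\det(\theta,e_i)>0\qquad\text{for all }\theta\in B\cap E\text{ and }i\in[3].
\end{equation}
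By (B3) and \eqref{Eq:Rays}, the set $B^+\cup B^-$ contains points
\[
q_1=u_1-t_1e_1,\qquad q_2=u_2+t_2e_2,\qquad q_3=u_3-t_3e_3,
\]
with $t_1,t_2,t_3>0$. Let $\sigma_i\in\{1,-1\}$ be the sign of the branch containing $q_i$.

Call $i\in\{1,3\}$ \emph{active} if $\det(\theta,u_2-u_i)\geq0$ for some $\theta\in B\cap E$, and call such a $\theta$ a \emph{witness} for $i$. By \eqref{Eq:Between}, every $\theta\in B\cap E$ is a witness for $1$ or for $3$. Since $q_2-q_i=(u_2-u_i)+t_2e_2+t_ie_i$, a witness for $i$ satisfies
\begin{equation}\label{Eq:Witness}
\det(\theta,q_2-q_i)>0.
\end{equation}

\begin{claim}\label{Claim:Same}
Some active index $i$ satisfies $\sigma_i=\sigma_2$.
\end{claim}

\begin{proof}
By symmetry, we may assume that $1$ is active and that $\sigma_1\neq\sigma_2$. By (B2), the vector $\theta_1=\sigma_2(q_2-q_1)$ lies in $B\cap E$. By \eqref{Eq:Witness} it is not a witness for $1$, so $3$ is active. If also $\sigma_3\neq\sigma_2$, then $\theta_3=\sigma_2(q_2-q_3)$ lies in $B$ too. But then $B$ contains
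\[
\lambda_1\theta_1+\lambda_3\theta_3=\sigma_2(\lambda_1t_1e_1+t_2e_2+\lambda_3t_3e_3)\in\sigma_2Q,
\]
contrary to \eqref{Eq:Q}.
\end{proof}

\begin{claim}\label{Claim:Facets}
Let $i$ be active, with $\sigma_i=\sigma_2=\sigma$. Then $\ell_i$ and $\ell_2$ meet in a single point $x_i$, and $\sigma B$ meets the relative interior of each of the three facets of the closed simplicial cone spanned by $x_i$, $-e_i$ and $e_2$.
\end{claim}

\begin{proof}
Let $\theta$ be a witness for $i$. We first show that
\begin{equation}\label{Eq:Sides}
\sigma\det(q_2-q_i,e_i)>0\qquad\text{and}\qquad\sigma\det(q_i-q_2,e_2)>0.
\end{equation}
By (B1), the rays from $q_2$ and from $q_i$ in the direction $\sigma\theta$ stay in a branch of $B$. If the first inequality fails, then by \eqref{Eq:Det} the ray from $q_2$ meets $\ell_i$, at a point $u_i+re_i$. Here
\[
r\det(\theta,e_i)=\det(\theta,q_2-u_i)=\det(\theta,u_2-u_i)+t_2\det(\theta,e_2)>0,
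\]
so $r>0$. If the second inequality fails, then the ray from $q_i$ meets $\ell_2$, at a point $u_2-re_2$. Here
\[
r\det(\theta,e_2)=\det(\theta,u_2-q_i)=\det(\theta,u_2-u_i)+t_i\det(\theta,e_i)>0,
\]
so again $r>0$. In both cases a branch meets one of the rays \eqref{Eq:Rays}, which is impossible. This proves \eqref{Eq:Sides}.

By \eqref{Eq:Sides}, $e_i$ is not a positive multiple of $e_2$. Both lie in $Q$, so $\Delta:=\det(e_2,e_i)\neq0$, and $x_i$ is well defined. Write
\[
q_i=x_i-ae_i,\qquad q_2=x_i+be_2,\qquad \sigma\theta=-\alpha e_i+\beta e_2.
\]
These three vectors lie in $\sigma B$, and it remains to check that $a,b,\alpha,\beta>0$. The inequalities \eqref{Eq:Sides} read $\sigma b\Delta>0$ and $\sigma a\Delta>0$, so $a$ and $b$ have the same sign. As $q_2-q_i=ae_i+be_2$, this sign is positive by \eqref{Eq:Det} and \eqref{Eq:Witness}. Hence $\sigma\Delta>0$. Finally, $\sigma\beta\Delta=\det(\theta,e_i)>0$ and $\sigma\alpha\Delta=\det(\theta,e_2)>0$, so $\alpha,\beta>0$.
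\end{proof}

Assign to each cone under consideration an index $i\in\{1,3\}$ as in Claim \ref{Claim:Same}. Suppose that $B,B'\in\B$, now with their original signs, receive the same index. The simplicial cone in Claim \ref{Claim:Facets} depends only on this index. Let $T$ be a triangular cross-section of it. Then $B$ or $-B$ contains a triangle with one vertex in the relative interior of each side of $T$, and so does $B'$ or $-B'$.

Two such triangles intersect. Otherwise some affine function would be positive on one of them and negative on the other. It would then have strictly opposite signs at the two ends of each of the three sides of $T$, which is impossible. Thus $B$ meets $B'$ or $-B'$, and \eqref{Eq:System} excludes the latter. So the cones with a given index are pairwise intersecting, as required. \hfill$\Box$

\section{Proof of Theorem \ref{Thm:Top}}\label{Sec:Top}

We use \v{C}ech cohomology $\check H^*$ with rational coefficients. A compact metric space is \emph{acyclic} if it has the cohomology of a point. We need three standard facts \cite[Chapter 6]{Spa}.
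\begin{itemize}
\item \emph{Alexander duality.} If $V\subset S^2$ is non-empty, open and connected, then $\check H^k(S^2\setminus V)=0$ for all $k\geq1$.
\item \emph{Continuity.} The cohomology of the intersection of a downward directed family of compact sets is the direct limit of their cohomologies.
\item \emph{The Vietoris--Begle theorem.} A continuous surjection between compact metric spaces with acyclic fibers induces an isomorphism in cohomology.
\end{itemize}

Suppose that $U$ exists. Let $Y_p=S^2\setminus(-U_p)$, and let $Z_p$ be the connected component of $Y_p$ that contains $U_p$. It is well defined by (i).

Each $Z_p$ is acyclic. Indeed, $\check H^k(Y_p)=0$ for $k\geq1$ by duality. The same holds for every relatively open and closed subset of $Y_p$, whose cohomology is a direct summand. A component of a compact metric space is the intersection of the open and closed sets that contain it, so $\check H^k(Z_p)=0$ for $k\geq 1$ by continuity.

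Next, the set
\[
G:=\{(p,f)\mid |p|\leq R,\ f\in Z_p\}
\]
is compact. To see that it is closed, let points $(p_k,f_k)\in G$ converge to $(p,f)$. Along a subsequence, $Z_{p_k}$ converges in the Hausdorff metric to a compact connected set $Z$ that contains $f$. Since $U$ is open, $Z$ contains $U_p$ and is disjoint from $-U_p$. Hence $Z\subset Z_p$, and $f\in Z_p$.

Let $G_0$ be the part of $G$ where $|p|=R$. Applying the Vietoris--Begle theorem to the projections of $G$ and $G_0$ onto the ball and its boundary, we find that $\check H^2(G)=0$, and that the map $G_0\to S^2$ given by $(p,f)\mapsto-p/R$ is non-zero on $\check H^2$.

For $(p,f)\in G_0$ we have $f\neq p/R$, since $p/R\in-U_p$ by (ii). So the segment from $-p/R$ to $f$ misses the origin, and the above map is homotopic to $(p,f)\mapsto f$. The latter map extends to $G$, and therefore vanishes on $\check H^2$. This is a contradiction. \hfill$\Box$

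\section{Proof of Theorem \ref{Thm:Lower}}\label{Sec:Lower}

Our sets will have support functions that dominate a single odd function $h$. This function oscillates on $M=4m+1$ widely separated scales, and each line will be relevant to at most four of them.

Fix unit vectors $a_1,\ldots,a_M$, any three of which are linearly independent. By compactness there is $\eta>0$ such that every unit vector $\nu$ satisfies $|\ip{\nu}{a_j}|<\eta$ for at most two indices $j$. Let $\eps>0$ be sufficiently small in terms of $m$ and $\eta$. The constants in $O(\cdot)$ depend only on $m$. Put $\delta_0=1$ and, for $j\in[M]$,
\[
\rho_j=\eps^{2j},\qquad \delta_j=\eps^3\rho_j\delta_{j-1},\qquad
h_j(v)=\rho_j\delta_j|v|\sin\frac{\ip{a_j}{v}}{\delta_j|v|},
\]
with $h_j(0)=0$. Each $h_j$ is odd and positively homogeneous. Its gradient is $O(\rho_j)$, and its second derivatives are $O(1/\delta_j)$ for $|v|\geq1$. Let $h=\sum_jh_j$.

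Let $\F$ consist of all compact convex sets $K$ in the ball of radius $2$ about the origin such that $\max_{y\in K}\ip{v}{y}\geq h(v)$ for all $v$. For $K,K'\in\F$ and every $v$,
\[
\min_{y\in K'}\ip{v}{y}\leq-h(-v)=h(v)\leq\max_{y\in K}\ip{v}{y}.
\]
So $K$ and $K'$ cannot be strictly separated, and $\F$ is pairwise intersecting.

\begin{claim}\label{Claim:Miss}
For any lines $\ell_1,\ldots,\ell_m$ orthogonal to a unit vector $u$, some member of $\F$ misses all of them.
\end{claim}

The claim implies the theorem by a compactness argument, as in \cite{CGH}. Only lines that meet the closed ball of radius $2$ matter, and the $m$-tuples of such lines that are parallel to a common plane form a compact space. The tuples that miss a given $K\in\F$ form an open subset. By the claim these subsets cover the space, and a finite subcover gives the required family.

\begin{proof}[Proof of Claim \ref{Claim:Miss}]
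Let $x=\nabla h(u)$, so that $|x|=O(\eps^2)$, and put $g(v)=h(v)-\ip{x}{v}$. The function $g$ is $\frac12$-Lipschitz, and it vanishes on $\reals u$ by Euler's identity. We will construct a set $K$ whose support function is at least $g$ and which misses the translated lines
\[
\ell_i-x=\{y\mid \ip{u}{y}=z_i,\ \ip{\nu_i}{y}=d_i\},
\]
where $\nu_i\perp u$ is a unit vector. The required set is then $K+x$.

Say that $\ell_i$ \emph{spoils} an index $j\in[M]$ if
\[
|\ip{\nu_i}{a_j}|<\eta,\qquad\text{or}\qquad |d_i|\in(\eps\rho_j,\ \rho_j/\eps],\qquad\text{or}\qquad |z_i|\in(\eps\rho_j\delta_j,\ \delta_j/\eps].
\]
In each of the last two conditions, the intervals for different $j$ are disjoint. So each line spoils at most four indices, and some $j$ is not spoiled by any line. Fix it, and write $\rho=\rho_j$, $\delta=\delta_j$, $L=\delta/\eps$ and $\varphi=\ip{a_j}{u}/\delta$. Let $a$ be the orthogonal projection of $a_j$ onto $u^\perp$. Replacing $u$ by $-u$ changes neither $x$ nor the spoiled indices, so we may assume that $\sin\varphi\geq0$.

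Let $w\perp u$ and $|w|\leq2L$. Then
\[
g(u+w)=\sum_{k=1}^M\bigl(h_k(u+w)-h_k(u)-\ip{\nabla h_k(u)}{w}\bigr).
\]
The terms with $k<j$ are $O(L^2/\delta_{j-1})=O(\eps\rho\delta)$. Those with $k>j$ are $O(\eps^2\rho L)=O(\eps\rho\delta)$. In the term $k=j$, replacing $|u+w|=1+O(L^2)$ by $1$ causes an error of $O(\rho L^2)=O(\eps\rho\delta)$. Therefore
\[
g(u+w)=\rho\delta\bigl(\psi(\ip{a}{w}/\delta)+O(\eps)\bigr),
\qquad \psi(s):=\sin(\varphi+s)-\sin\varphi-s\cos\varphi.
\]
Choose $s_0\in\{\pi,-\pi\}$ with $s_0\cos\varphi\geq0$. Then $\psi(s_0)=-2\sin\varphi-\pi|\cos\varphi|\leq-2$. As $\psi$ is $2$-Lipschitz,
\begin{equation}\label{Eq:Vee}
g(u+w)\leq\rho\delta\bigl(-1+2|\ip{a}{w}/\delta-s_0|\bigr).
\end{equation}

Let $K$ be the convex hull of the disc $D=\{y-Lu\mid y\perp u,\ |y|\leq1\}$ and the segment
\[
y(\lambda)=2\lambda\rho a-(1+2\lambda s_0)\rho\delta u,\qquad -1\leq\lambda\leq1.
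\]
Consider $v=tu+w$ with $w\perp u$. If $|w|\geq2Lt$, then $\max_{y\in D}\ip{v}{y}=|w|-Lt\geq|w|/2\geq g(v)$. Otherwise we may scale $v$ so that $t=1$ and $|w|<2L$. Then $\max_\lambda\ip{v}{y(\lambda)}$ equals the right-hand side of \eqref{Eq:Vee}. So the support function of $K$ is at least $g$, and $K+x\in\F$.

Suppose that $\ell_i-x$ contains a point $(1-t)y(\lambda)+ty'$ of $K$, with $y'\in D$ and $t\in[0,1]$. Then
\[
z_i=-(1-t)(1+2\lambda s_0)\rho\delta-tL.
\]
In particular $|z_i|\leq L$. Since $j$ is not spoiled, it follows that $|z_i|\leq\eps\rho\delta$. The displayed equation now gives $t=O(\eps\rho)$ and $(1-t)(1+2\lambda s_0)\leq\eps$, whence $|\lambda|\geq1/7$. Consequently
\[
d_i=2(1-t)\lambda\rho\ip{\nu_i}{a_j}+O(\eps\rho)
\]
satisfies $\eta\rho/4\leq|d_i|\leq3\rho$. So $\ell_i$ spoils $j$, a contradiction.
\end{proof}

\section{Discussion}\label{Sec:Discuss}

\noindent{\bf Infinite families and higher dimensions.} A family of compact convex sets in $\reals^3$ can be crossed by $k$ lines whenever all of its finite subfamilies can \cite{CGH}. So $14$ lines also suffice for infinite pairwise intersecting families of compact convex sets. For $d\geq3$, projecting to $\reals^3$ shows that every finite family of pairwise intersecting convex sets in $\reals^d$ is crossed by $14$ flats of dimension $d-2$ through a common flat of dimension $d-3$.

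\medskip
\noindent{\bf Open problems.}
\begin{enumerate}
\item Do three lines always suffice, and can they be chosen concurrent? By Theorem \ref{Thm:Lower} this would be optimal. Our proof of Lemma \ref{Lem:Dominant}(a) pays for a block and for its complement separately, so a substantial improvement seems to require lines that serve both.
\item What is the optimal constant in Theorem \ref{Thm:Rubin}? It lies between $1/13$ and $4/5$.
\item The common point in Theorem \ref{Thm:Main}(a) is found topologically. For polytopes, can suitable lines be computed in near-linear time?
\end{enumerate}

\end{document}
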